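\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\bF}{\mathbf F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\AGF}{A_{\Gamma|F}}

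\title{Outer automorphism groups of lattices in Lie groups\\ and arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Baues and Grunewald, polycyclic-by-finite groups have arithmetic outer automorphism groups. We remove the solvability hypothesis. If $N$ is a polycyclic-by-finite normal subgroup of an arbitrary finitely generated group $\Gamma$, then the outer automorphisms of $\Gamma$ which lie over a given finite subgroup of $\Out(\Gamma/N)$ form an arithmetic group. We use this to describe $\Out(\Gamma)$ for every lattice $\Gamma$ in a connected Lie group. In particular, all groups commensurable with $\Gamma$ have arithmetic outer automorphism group if and only if the Lie algebra has no ideal $\lie{sl}(2,\R)$ on which $\Gamma$ acts through a discrete group.
\end{abstract}

\tableofcontents

\section{Introduction}

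\subsection{The main results}

A group is \emph{arithmetic} if it is isomorphic to a subgroup of $\cA(\Q)$ commensurable with $\cA(\Z)$, for some $\Q$-defined linear algebraic group $\cA$. This is strictly stronger than having an arithmetic subgroup of finite index, see \cite{GP}. Two abstract groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

Baues and Grunewald \cite[Theorem 1.1]{BG} proved that $\Out(\Gamma)$ is arithmetic whenever $\Gamma$ is polycyclic-by-finite, that is, whenever $\Gamma$ is commensurable with a lattice in a connected solvable Lie group. In this paper we determine how far their theorem extends to lattices in arbitrary connected Lie groups.

Let $\Gamma$ be a lattice in a connected Lie group $G$ with Lie algebra $\lie g$. If $\lie s\cong\lie{sl}(2,\R)$ is an ideal of $\lie g$, the adjoint action on $\lie s$ defines an epimorphism $G\to\PSL(2,\R)$. If the image of $\Gamma$ is discrete, we call this image a \emph{Fuchsian factor} of $\Gamma$. It is a lattice in $\PSL(2,\R)$. Such factors turn out to be the only obstruction.

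\begin{theorem}\label{main}
For a lattice $\Gamma$ in a connected Lie group the following are equivalent:
\begin{itemize}
\item[i)] $\Out(\Gamma')$ is an arithmetic group for every group $\Gamma'$ commensurable with $\Gamma$.
\item[ii)] $\Out(\Gamma')$ has an arithmetic subgroup of finite index for every subgroup $\Gamma'$ of finite index in $\Gamma$.
\item[iii)] $\Gamma$ has no Fuchsian factor.
\end{itemize}
\end{theorem}

Thus $\Out(\Gamma)$ is arithmetic for every lattice $\Gamma$ in a Lie group with finitely many components whose Lie algebra has no direct factor $\lie{sl}(2,\R)$. We allow compact factors, factors of rank one, and Levi factors $\lie{sl}(2,\R)$ which act non-trivially on the radical. The lattice need not be linear, or even residually finite (see \cite{Deligne} for such lattices).

The arithmeticity comes from a purely group theoretic result. For a normal subgroup $N$ of a group $\Gamma$, let $\Aut(\Gamma,N)$ be the group of automorphisms which map $N$ onto itself, and let $\Out(\Gamma,N)$ be its image in $\Out(\Gamma)$.

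\begin{theorem}\label{relative}
Let $\Gamma$ be any finitely generated group and $N$ a polycyclic-by-finite normal subgroup. Then the preimage of every finite subgroup under the natural homomorphism
$$\Out(\Gamma,N)\longrightarrow\Out(\Gamma/N)$$
is an arithmetic group. In particular, the kernel is arithmetic.
\end{theorem}

The theorem of Baues and Grunewald is the case $N=\Gamma$. No further hypothesis is placed on $\Gamma/N$. In Section \ref{examples} we show that finite generation cannot be omitted, and that ``finite subgroup'' cannot be replaced by ``cyclic subgroup''.

We mention the closest earlier work. For polycyclic-by-finite $\Gamma$, Wehrfritz \cite{Wehrfritz} had shown before \cite{BG} that $\Out(\Gamma)$ is linear over $\Z$. Der\'e and Pengitore \cite{DP} extend parts of \cite{BG} within the class of virtually solvable groups. Under a hypothesis on the Fitting subgroup, they show that a natural image of $\Out(\Gamma)$ is $S$-arithmetic. For lattices in centreless semisimple groups without compact factors, the implication from iii) to i) is a consequence of strong rigidity \cite{Mostow2,Prasad,Margulis}, and $\Out(\Gamma)$ is then finite. For closed surface groups of genus at least two, the failure of arithmeticity is due to Ivanov \cite{Ivanov}. Between the solvable and the semisimple case, Grunewald and Platonov \cite{GP} proved rigidity theorems for arithmetic groups with radical. Studenmund \cite{Studenmund} described the abstract commensurators of lattices in simply connected solvable Lie groups and in certain other linear Lie groups.

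\subsection{Outline of the proofs and more results}

The proof in \cite{BG} embeds $\Gamma$ into its algebraic hull, and $\Aut(\Gamma)$ into the automorphism group of the hull. There is no such embedding in the situation of Theorem \ref{relative}. We use only the Malcev completion of a torsion-free characteristic subgroup $F$ of finite index in the Fitting subgroup $\Fitt(N)$. As in \cite{BG}, the central object is the group $\AGF$ of automorphisms which induce the identity on $\Gamma/F$. In Section \ref{secaut} we show that it is arithmetic, and that its image has finite index in the group we are interested in. Section \ref{secquot} contains the passage to the quotient by inner automorphisms.

In Section \ref{seclat} we turn to lattices and obtain the following description, which holds without exception.

\begin{theorem}\label{structure}
Let $\Gamma$ be a lattice in a connected Lie group, with Fuchsian factors $\Lambda_1,\dots,\Lambda_s$. Then there are a subgroup $\Out_0(\Gamma)$ of finite index in $\Out(\Gamma)$ and a natural homomorphism
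$$\rho:\ \Out_0(\Gamma)\longrightarrow\Out(\Lambda_1)\times\dots\times\Out(\Lambda_s)$$
whose kernel is an arithmetic group and whose image has finite index.
\end{theorem}

We can also decide arithmeticity for most individual lattices which do have Fuchsian factors. A lattice in $\PSL(2,\R)$ has \emph{type} $(g,n)$ if its quotient orbifold has genus $g$ and altogether $n$ cone points and cusps. We call it \emph{small} if it is not isomorphic to any lattice in $\PSL(2,\R)$ of type $(g,n)$ with $3g-3+n\ge2$.

\begin{theorem}\label{individual}
Let $\Gamma$ be a lattice in a connected Lie group.
\begin{itemize}
\item[i)] If $\Out(\Lambda)$ is finite for every Fuchsian factor $\Lambda$ of\/ $\Gamma$, then $\Out(\Gamma)$ is arithmetic.
\item[ii)] If some Fuchsian factor of\/ $\Gamma$ is not small, then $\Out(\Gamma)$ has no arithmetic subgroup of finite index.
\end{itemize}
\end{theorem}

The small groups with infinite outer automorphism group are the cocompact groups of types $(0,4)$ and $(1,1)$, the free products of three non-trivial cyclic groups of which at most one is infinite, and the free group $F_2$ of rank two. Only $F_2$ is torsion-free. We do not give a criterion for the individual lattices which Theorem \ref{individual} leaves out. We do show that no criterion can depend on the Fuchsian factors alone. Indeed $\Out(F_2)=\GL(2,\Z)$ is arithmetic, whereas we have:

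\begin{proposition}\label{sporadic}
The group $(\R^4\rtimes\mathrm{SO}(4))\times\PSL(2,\R)$ contains a lattice $\Gamma$ whose only Fuchsian factor is $F_2$, and for which $\Out(\Gamma)$ has no arithmetic subgroup of finite index.
\end{proposition}

The negative results are proved in Section \ref{secnon}.

\subsection{Applications}

Theorem \ref{relative} gives at once:

\begin{corollary}
Let $\Gamma$ be a finitely generated group with a characteristic polycyclic-by-finite subgroup $N$ such that $\Out(\Gamma/N)$ is finite. Then $\Out(\Gamma)$ is arithmetic.
\end{corollary}

For example, let $X$ be the total space of a bundle of compact infra-solvmanifolds over a closed negatively curved manifold $Y$ of dimension at least three. The group $\pi_1(Y)$ has no non-trivial solvable-by-finite normal subgroup, and $\Out(\pi_1(Y))$ is finite \cite{Gromov}. Hence the group $\Out(\pi_1(X))$ of classes of homotopy self-equivalences of $X$ is arithmetic.

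Our results also apply to arithmetic groups themselves.

\begin{corollary}\label{corarith}
Let $\Gamma$ be an arithmetic subgroup of a connected $\Q$-defined linear algebraic group $\cH$. Suppose that $\cH$ has no almost $\Q$-simple normal subgroup whose group of real points is locally isomorphic to the product of\/ $\mathrm{SL}(2,\R)$ and a compact group. Then $\Out(\Gamma)$ is arithmetic.
\end{corollary}

Arithmetic groups are finitely presented, and so is $\Out(\Lambda)$ for every lattice $\Lambda$ in $\PSL(2,\R)$, see \cite{PR,FM,McCool}. Theorem \ref{structure} therefore implies:

\begin{corollary}
For every lattice $\Gamma$ in a connected Lie group, $\Out(\Gamma)$ is finitely presented.
\end{corollary}

\section{Prerequisites on arithmetic groups and lattices}

We write $\Inn_\gamma$ for conjugation by $\gamma\in\Gamma$. For a subgroup $X\le\Gamma$ we put $\Inn_X=\{\Inn_x\mid x\in X\}\le\Aut(\Gamma)$. If $X$ is normal, we put
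$$A_{\Gamma|X}=\{\phi\in\Aut(\Gamma)\mid\phi(\gamma)\gamma^{-1}\in X\text{ for all }\gamma\in\Gamma\}.$$
The centre of a group $X$ is denoted by $\mathrm Z(X)$.

\subsection{Arithmetic groups}

All algebraic groups in this subsection are linear and defined over $\Q$. We use the following known facts.

\begin{itemize}
\item[\bf AR1:] Images of arithmetic subgroups under surjective $\Q$-homomorphisms are arithmetic, and so are intersections with $\Q$-closed subgroups. An arithmetic group has a torsion-free subgroup of finite index, and its abelian subgroups are finitely generated.

\item[\bf AR2:] Let $A$ be an arithmetic subgroup of $\cA$, and let $B\le A$ be a subgroup of unipotent elements with Zariski-closure $\cB$. Then $A$ has a subgroup $A'$ of finite index with $A'\cap\cB\le B$.

\item[\bf AR3:] A finitely generated torsion-free nilpotent group $F$ is an arithmetic subgroup of a unipotent group $\bF$, its Malcev completion. Automorphisms of $F$ extend uniquely to $\bF$, and $\Aut(F)$ is an arithmetic subgroup of the algebraic group $\Aut(\bF)$. Hence $F^k\rtimes\Aut(F)$ is arithmetic in $\bF^k\rtimes\Aut(\bF)$, where $F^k$ is the direct product of $k$ copies.

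\item[\bf AR4:] Let a group $E$ contain a normal subgroup $A$ of finite index which is a Zariski-dense arithmetic subgroup of $\cA$. If conjugation by each element of $E$ extends from $A$ to a $\Q$-automorphism of $\cA$, then $E$ is arithmetic.

\item[\bf AR5:] Let a finite group act by $\Q$-automorphisms on a torus $\cT$. For every invariant $\Q$-subtorus $\cT_0$ there is an invariant $\Q$-subtorus $\cT_1$ such that $\cT=\cT_0\cT_1$ and $\cT_0\cap\cT_1$ is finite.

\item[\bf AR6:] Every arithmetic group has a torsion-free subgroup of finite index of the form
$$O=R\rtimes(\Delta_1\times\dots\times\Delta_t)$$
with the following properties. The group $O$ is Zariski-dense in a connected group $\cO$, and $R$ lies in the solvable radical of $\cO$. The $\Delta_j$ are arithmetic subgroups of the almost $\Q$-simple factors $\cL_j$ of a semisimple Levi subgroup. Each $\Delta_j$ is isomorphic to an irreducible lattice in a connected centreless semisimple Lie group without compact factors.
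\end{itemize}

For AR1 see \cite[Chapter 4]{PR}. Statement AR6 follows from AR1, the Levi decomposition and the theorem of Borel and Harish-Chandra. In AR2 the group $B$ has finite index in $A\cap\cB$, so the statement is the congruence subgroup property of unipotent groups. For this and for AR3 see \cite[Chapters 4 and 6]{Segal}. Statement AR4 is due to Grunewald and Platonov, see \cite[Lemma 10.3]{BG}. Finally, AR5 is Maschke's theorem for the character module.

\subsection{Lattices in Lie groups}\label{prelat}

Let $\Gamma$ be a lattice in a connected Lie group $G$. Let $\pi:G\to\bar G$ be the projection onto the largest centreless semisimple quotient without compact factors, and put $N=\Gamma\cap\ker\pi$.

\begin{itemize}
\item[\bf LA1:] The group $\Gamma$ is finitely generated, $\pi(\Gamma)$ is a lattice in $\bar G$, and $N$ is polycyclic-by-finite.

\item[\bf LA2:] There is a decomposition $\bar G=G_1\times\dots\times G_r$, with projections $p_i:G\to G_i$, such that $\Lambda_i=p_i(\Gamma)$ is an irreducible lattice in $G_i$. The group $\pi(\Gamma)$ has finite index in $\prod\Lambda_i$. If $G_i$ is not simple, then $\Lambda_i$ projects densely to each of its simple factors. A non-trivial normal subgroup of $\Lambda_i$ is Zariski-dense in $G_i$. Hence it has trivial centralizer and is not solvable-by-finite.

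\item[\bf LA3:] If $G_i\not\cong\PSL(2,\R)$, then $\Out(\Lambda_i)$ is finite.

\item[\bf LA4:] If $G$ has no non-trivial compact connected normal subgroup, then the nilradical of $G$ is simply connected and meets $\Gamma$ in a lattice.

\item[\bf LA5:] If $H$ is a closed normal subgroup of $G$ and $\Gamma H$ is closed, then $\Gamma\cap H$ is a lattice in $H$. A lattice in a Lie group is a lattice in every closed subgroup which contains it.
\end{itemize}

For LA1 see \cite[Sections 1 and 2]{GS} together with \cite[Chapters III and V]{Rag}. For LA2 and LA5 see \cite[Chapters V and I]{Rag}. Statement LA3 follows from strong rigidity \cite{Mostow2,Prasad,Margulis}. Statement LA4 is due to Mostow \cite[Lemma 3.9]{Mostow1}, see also the account in \cite{Geng}.

\subsection{Fuchsian groups}

Let $\Lambda$ be a lattice in $\PSL(2,\R)$. We define
\begin{equation}\label{path}
P=\langle\,a,b,c,d\mid[a,b]=[b,c]=[c,d]=1\,\rangle .
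\end{equation}

\begin{lemma}\label{fuchs}
The following hold:
\begin{itemize}
\item[i)] Let $\Delta$ be an irreducible lattice in a connected centreless semisimple Lie group without compact factors and of real rank at least two. Then every homomorphism $\Delta\to\Out(\Lambda)$ has finite image.
\item[ii)] If $\Lambda$ is not small, then every subgroup of finite index in $\Out(\Lambda)$ contains a copy of $P$.
\end{itemize}
\end{lemma}

\begin{proof}
i) For closed surface groups this is the theorem of Farb and Masur \cite{FMasur}, and for free groups it is the theorem of Bridson and Wade \cite{BW}. In general, choose a torsion-free characteristic subgroup $\Lambda_0$ of finite index in $\Lambda$. Its centralizer is trivial, so $\Aut(\Lambda)/\Inn_{\Lambda_0}$ embeds into the virtually torsion-free group $\Out(\Lambda_0)$. It also maps onto $\Out(\Lambda)$ with finite kernel. Hence a subgroup of finite index in $\Out(\Lambda)$ embeds into $\Out(\Lambda_0)$, and i) follows.

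ii) We may assume that $\Lambda$ has type $(g,n)$ with $3g-3+n\ge2$. The pure mapping class group of the surface of genus $g$ with $n$ punctures embeds into $\Out(\Lambda)$, see \cite{MH}. This surface contains an essential five-holed sphere or two-holed torus, so its curve graph contains an induced pentagon. We obtain four essential simple closed curves such that consecutive ones are disjoint and all other pairs intersect essentially. By Koberda's theorem \cite[Theorem 1.1]{Koberda}, for all large $m$ the $m$-th powers of the Dehn twists about finitely many distinct curves generate the right-angled Artin group of their disjointness graph. Here this group is $P$. For suitable $m$ it lies in any given subgroup of finite index.
\end{proof}

\section{An arithmetic subgroup of $\Aut(\Gamma)$}\label{secaut}

In this section $\Gamma$ is a finitely generated group and $N$ is a polycyclic-by-finite normal subgroup. We fix a torsion-free characteristic subgroup $F$ of finite index in $\Fitt(N)$. Then $\AGF$ is a normal subgroup of $\Aut(\Gamma,N)$ which contains $\Inn_F$.

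\subsection{The algebraic structure of $\AGF$}

\begin{proposition}\label{agf}
The group $\AGF$ is a Zariski-dense arithmetic subgroup of a $\Q$-defined linear algebraic group $\cA$ such that:
\begin{itemize}
\item[i)] conjugation by any element of $\Aut(\Gamma,N)$ extends to a $\Q$-automorphism of $\cA$,
\item[ii)] the elements of $\Inn_F$ are unipotent in $\cA$.
\end{itemize}
\end{proposition}

\begin{proof}
For $\phi\in\Aut(\Gamma,N)$ let $\phi_{\bF}$ be the extension of $\phi|_F$ to the Malcev completion $\bF$. In particular, $\Gamma$ acts on $\bF$ by $\Q$-automorphisms. We compute in the group
$$(\bF\rtimes\Gamma)\big/\{(f^{-1},f)\mid f\in F\},$$
which contains $\Gamma$ and the normal subgroup $\bF$, with $\bF\cap\Gamma=F$.

Choose generators $\gamma_1,\dots,\gamma_k$ of $\Gamma$, put $\cH=\bF^k\rtimes\Aut(\bF)$, and define
$$\iota:\AGF\to\cH(\Q),\qquad
\iota(\phi)=\big(\gamma_1\phi(\gamma_1)^{-1},\dots,\gamma_k\phi(\gamma_k)^{-1};\,\phi_{\bF}\big).$$
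This map is injective. It is a homomorphism because
$$\gamma\,\phi\psi(\gamma)^{-1}=\gamma\phi(\gamma)^{-1}\cdot\phi\big(\gamma\psi(\gamma)^{-1}\big).$$
Let $\cA$ be the Zariski-closure of its image.

For a group word $w$ in $k$ letters and $h=(z_1,\dots,z_k;\alpha)\in\cH$ put
$$z_w(h)=w(\gamma_1,\dots,\gamma_k)\cdot w(z_1^{-1}\gamma_1,\dots,z_k^{-1}\gamma_k)^{-1}.$$
This is a product of conjugates of the $z_i^{\pm1}$ by fixed elements of $\Gamma$. Hence $z_w:\cH\to\bF$ is a $\Q$-defined morphism of varieties. If $w$ represents $\gamma\in\Gamma$, then $z_w(\iota(\phi))=\gamma\phi(\gamma)^{-1}$. Consequently the equations
\begin{equation}\label{eqs}
z_w(h)=f\,\alpha(f)^{-1}\qquad(w\text{ any word representing an element }f\in F)
\end{equation}
hold on $\iota(\AGF)$, and therefore on $\cA$.

Now let $h\in\cA\cap(F^k\rtimes\Aut(F))$. The equations \eqref{eqs} with $f=1$ say that $\gamma_i\mapsto z_i^{-1}\gamma_i$ defines an endomorphism $\phi$ of $\Gamma$. The remaining equations say that $\phi|_F=\alpha|_F$. Since $\phi$ induces the identity on $\Gamma/F$, it is an automorphism, and $h=\iota(\phi)$. Thus
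$$\iota(\AGF)=\cA\cap(F^k\rtimes\Aut(F)),$$
which is arithmetic in $\cA$ by AR3.

To prove i), let $\sigma\in\Aut(\Gamma,N)$, and let $w_i$ represent $\sigma^{-1}(\gamma_i)$. The $\Q$-defined morphism of varieties
$$h\longmapsto\big(\sigma_{\bF}(z_{w_1}(h)),\dots,\sigma_{\bF}(z_{w_k}(h));\,\sigma_{\bF}\alpha\sigma_{\bF}^{-1}\big)$$
takes $\iota(\phi)$ to $\iota(\sigma\phi\sigma^{-1})$. By density it restricts to a homomorphism $\cA\to\cA$, and the same construction for $\sigma^{-1}$ gives the inverse. Finally, $\iota(\Inn_F)$ lies in the unipotent group $\bF^k\rtimes\Inn(\bF)$, which proves ii).
\end{proof}

\subsection{The index of $\AGF\cdot\Inn_N$}

For $N=\Gamma$ without non-trivial finite normal subgroups, the next result corresponds to \cite[Proposition 9.1]{BG}. The rigidity of tori used there is replaced by a computation with determinants.

\begin{proposition}\label{index}
The subgroup $\AGF\cdot\Inn_N$ has finite index in $A_{\Gamma|N}$.
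\end{proposition}

\begin{proof}
The group $N/F$ is finitely generated and abelian-by-finite, see \cite{Segal}. Choose a characteristic subgroup $N_0\ge F$ of finite index in $N$ such that $M=N_0/F$ is free abelian. Let $V$ be the direct sum of the upper central factors of $F$, tensored with $\C$. The group $\Aut(\Gamma,N)$ acts on $V$, and $\Inn_F$ acts trivially. Let $V=V_1\oplus\dots\oplus V_m$ be the decomposition into generalized weight spaces for the abelian group $M$.

Since $\Inn_{N_0}$ is normal in $\Aut(\Gamma,N)$, the latter group permutes the $V_j$. Let $W$ be the kernel of this permutation action, and consider the homomorphism
$$\delta:W\to(\C^*)^m,\qquad\delta(\phi)=\big(\det(\phi|_{V_j})\big)_j .$$
The group $\Gamma_1=\{\gamma\in\Gamma\mid\Inn_\gamma\in W\}$ is normal of finite index in $\Gamma$ and contains $N_0$. Write $\delta(\gamma)=\delta(\Inn_\gamma)$ for $\gamma\in\Gamma_1$. Since $\Inn_{\phi(\gamma)}=\phi\Inn_\gamma\phi^{-1}$, we have
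\begin{equation}\label{det}
\delta(\phi(\gamma))=\delta(\gamma)\qquad(\phi\in W,\ \gamma\in\Gamma_1).
\end{equation}

We claim that $N_0\cap\ker\delta=F$. Let $x\in N_0$ with $\delta(x)=1$. The element $x$ has only one eigenvalue on each $V_j$, so all its eigenvalues are roots of unity. Hence some power $x^e$, $e\ge1$, is unipotent on $V$, and $\langle F,x^e\rangle$ is nilpotent. This group is normal in $N_0$, so it lies in $\Fitt(N_0)\le\Fitt(N)$. Therefore $x$ has finite order modulo $F$, and $x\in F$. This proves the claim. In particular $[\Gamma_1,N_0]\le F$, so that $M$ is a module for the finite group $\mu=\Gamma/\Gamma_1$.

As $\Gamma$ is finitely generated and $N/N_0$ is finite, $A_{\Gamma|N}$ induces only finitely many automorphisms of $\Gamma/N_0$. Hence $W_0=W\cap A_{\Gamma|N_0}$ has finite index in $A_{\Gamma|N}$. For $\phi\in W_0$ define a cocycle $c_\phi:\Gamma\to M$ by
$$c_\phi(\gamma)=\phi(\gamma)\gamma^{-1}F .$$
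By \eqref{det} and the claim, $c_\phi$ vanishes on $\Gamma_1$. Thus it factors over $\mu$, and $\phi$ acts trivially on $M$. It follows that $\phi\mapsto c_\phi$ is a homomorphism $W_0\to\mathrm Z^1(\mu,M)$. Its kernel lies in $\AGF$, and it maps $\Inn_{N_0}\le W_0$ onto the group of coboundaries. The proposition follows because $\mathrm H^1(\mu,M)$ is finite.
\end{proof}

\section{Arithmetic quotients}\label{secquot}

The following criterion is a variant of \cite[Proposition 10.8]{BG} in which the ambient group need not be linear. The idea of moving central elements from a torus into a vector group is taken from \cite[Proposition 10.7]{BG}.

\begin{proposition}\label{criterion}
Let $E$ be a group with normal subgroups $A$, $I$ and $B\le A\cap I$. Assume:
\begin{itemize}
\item[i)] $A$ is a Zariski-dense arithmetic subgroup of a $\Q$-defined linear algebraic group $\cA$, and conjugation by each element of $E$ extends to a $\Q$-automorphism of $\cA$,
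\item[ii)] $B$ consists of unipotent elements, and $[A,I]\le B$,
\item[iii)] $A\cdot I$ has finite index in $E$.
\end{itemize}
Then $E/I$ is an arithmetic group.
\end{proposition}

\begin{proof}
By density, the extensions in i) define an action of $E$ on $\cA$. The Zariski-closure $\cB$ of $B$ is unipotent, normal and $E$-invariant. The image of $A\cap I$ in $\cA/\cB$ is abelian, so the unipotent elements of $A\cap I$ form a subgroup, which is normal in $E$. We replace $B$ by this subgroup. The hypotheses persist, and the image of $A\cap I$ under $q:\cA\to\cA/\cB$ now has no non-trivial unipotent element.

Put $\cH=(\cA/\cB)^\circ$. By AR1 and AR2 there is a subgroup $A_1$ of finite index in $A$ such that $A_1\cap\cB=B$ and such that $\Omega=q(A_1)$ is torsion-free and contained in $\cH$. By ii), $A_1$ is normalized by $A_1I$, which has finite index in $E$. After intersecting finitely many conjugates we may assume that $A_1$ is normal in $E$. Then $\Omega\cong A_1/B$ is a Zariski-dense arithmetic subgroup of $\cH$, the subgroup $D=q(A_1\cap I)$ is central in $\cH$, and
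$$\Omega/D\cong A_1I/I$$
is a normal subgroup of finite index in $E/I$.

The group $E$ acts on $\cH$ and preserves $\Omega$ and $D$. Here $I$ acts trivially and $A_1$ acts by inner automorphisms. Let $\cT$ be the largest torus quotient of $\cH$, and let $\cZ$ be the largest central torus in $\cH$. Then $E$ acts on $\cT$ and on $\cZ$ through a finite group, and the map $\cZ\to\cT$ has finite kernel. Apply AR5 to the image of $\cZ$, and let $\cH_1\le\cH$ be the preimage of the resulting complement. It is $\Q$-closed and $E$-invariant, $\cH=\cZ\cH_1$, and $\cZ\cap\cH_1$ is finite. Put
$$X=\Omega\cap\cZ,\qquad\Omega_1=\Omega\cap\cH_1 .$$
By AR1, $X$ is free abelian of finite rank and $X\Omega_1$ has finite index in $\Omega$. This product is direct, since $\Omega$ is torsion-free.

The identity component of $\mathrm Z(\cH)\cap\cH_1$ is unipotent. Since $D$ is torsion-free and has no non-trivial unipotent element, $D\cap\Omega_1=\{1\}$. Hence $D_0=D\cap(X\times\Omega_1)$ projects isomorphically onto an $E$-invariant subgroup $X_0$ of $X$. By Maschke's theorem there is an $E$-invariant subgroup $X_1\le X$ such that $X_0\cap X_1=\{1\}$ and $X_0X_1$ has finite index in $X$. It follows that
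$$(X_1\times\Omega_1)\cap D=\{1\},\qquad(X_1\times\Omega_1)\cdot D_0=X_0X_1\times\Omega_1 .$$
So $X_1\times\Omega_1$ maps isomorphically and $E$-equivariantly onto a normal subgroup of finite index in $E/I$.

Finally, $X_1\times\Omega_1$ is a Zariski-dense arithmetic subgroup in the product of the vector group $X_1\otimes\C$ with the Zariski-closure of $\Omega_1$. The action of $E$ extends to an action by $\Q$-automorphisms on both factors. By AR4, $E/I$ is arithmetic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
Let $E\le\Aut(\Gamma,N)$ be the preimage of a finite subgroup of $\Out(\Gamma/N)$, and put
$$A=\AGF,\qquad I=\Inn_\Gamma,\qquad B=\Inn_F .$$
For $\phi\in A$ and $\gamma\in\Gamma$ we have $\phi\Inn_\gamma\phi^{-1}\Inn_\gamma^{-1}=\Inn_{\phi(\gamma)\gamma^{-1}}\in B$. Together with Proposition \ref{agf}, this gives conditions i) and ii) of Proposition \ref{criterion}. The group $A_{\Gamma|N}\cdot\Inn_\Gamma$ has finite index in $E$, so condition iii) follows from Proposition \ref{index}. Hence $E/\Inn_\Gamma$ is arithmetic.
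\end{proof}

\section{The outer automorphism group of a lattice}\label{seclat}

From now on $\Gamma$ is a lattice in a connected Lie group $G$. We use the notation of Section \ref{prelat}, and put $K_i=\Gamma\cap\ker p_i$. By LA2, every Fuchsian factor occurs among the $\Lambda_i$. We number them so that the Fuchsian factors are $\Lambda_1,\dots,\Lambda_s$.

\subsection{The action on the irreducible factors}

\begin{lemma}\label{permute}
The subgroup $N$ is characteristic in $\Gamma$, and $\Aut(\Gamma)$ permutes the subgroups $K_1,\dots,K_r$.
\end{lemma}

\begin{proof}
By LA1 and LA2, $N$ is the largest solvable-by-finite normal subgroup of $\Gamma$. Let $X$ be a non-trivial normal subgroup of $\Gamma/N=\pi(\Gamma)$. By LA2, its centralizer in $\Gamma/N$ is the intersection of those $K_i/N$ for which $X$ has non-trivial image in $\Lambda_i$. The choice $X=\pi(\Gamma)\cap G_i$ gives $K_i/N$ itself, and no $K_i$ contains another. Thus the $K_i/N$ are precisely the maximal centralizers of non-trivial normal subgroups of $\Gamma/N$.
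\end{proof}

Let $\Aut_0(\Gamma)$ be the group of automorphisms which preserve every $K_i$, and put $\Out_0(\Gamma)=\Aut_0(\Gamma)/\Inn_\Gamma$. This group has finite index in $\Out(\Gamma)$, and we obtain homomorphisms
$$\rho_i:\Out_0(\Gamma)\to\Out(\Lambda_i)\qquad(1\le i\le r).$$

\begin{proposition}\label{rigid}
If $\Lambda_i$ is not a Fuchsian factor, then $\rho_i$ has finite image.
\end{proposition}

\begin{proof}
By LA3 we may assume that $G_i=\PSL(2,\R)$. Let $\lie g=\lie l\ltimes\lie r$ be a Levi decomposition, and let $\lie s$ be the simple factor of $\lie l$ which corresponds to $G_i$. By hypothesis $\lie s$ is not an ideal of $\lie g$, so it acts non-trivially on the radical $\lie r$.

Let $C$ be the largest compact connected normal subgroup of $G$. Then $G$ acts on the Lie algebra of $C$ through a compact group, so $\lie s$ acts trivially on it. By complete reducibility, $\lie s$ acts non-trivially on the radical of the Lie algebra of $G/C$. For the same reason it acts non-trivially on the nilradical $\lie n$ of that Lie algebra.

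Let $\sigma:G\to\GL(\lie n\otimes\C)$ be the adjoint action, and let $\cH$ be the Zariski-closure of $\sigma(G)$. The Zariski-closure of the image of the radical of $G$ is solvable and normal in $\cH$. Hence the complexification of $d\sigma(\lie l)$ is a Levi subalgebra of $\mathrm{Lie}(\cH)$, and $\lie s\otimes\C$ is a simple quotient of $\mathrm{Lie}(\cH)$. The action of $\cH$ on this quotient is a homomorphism of algebraic groups
$$\theta:\cH\to\Aut(\lie s\otimes\C)=\PGL(2,\C),\qquad\text{with }\theta\circ\sigma=p_i .$$

We now relate $\sigma$ to the abstract group $\Gamma$. Choose $F\le\Fitt(N)$ as in Section \ref{secaut}, and let $\lie f$ be the complex Lie algebra of its Malcev completion. The group $\Gamma$ maps with finite kernel onto a lattice in $G/C$. Let $\Gamma_{\lie n}\le N$ be the preimage in $\Gamma$ of the nilradical of $G/C$. It is normal in $\Gamma$ and nilpotent-by-finite, so $F\cap\Gamma_{\lie n}$ has finite index in $\Gamma_{\lie n}$. By LA4, $F\cap\Gamma_{\lie n}$ maps isomorphically onto a lattice in the simply connected nilradical. This identifies $\lie n\otimes\C$ with a $\Gamma$-submodule of $\lie f$.

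Let $\cL$ be the Zariski-closure of the image of $\Gamma$ in $\GL(\lie f)$. Restriction to $\lie n\otimes\C$, followed by $\theta$, is a homomorphism of algebraic groups $\theta':\cL\to\PGL(2,\C)$ which induces $p_i$ on $\Gamma$. It is surjective because $\Lambda_i$ is Zariski-dense.

The group $\Aut(\Gamma)$ acts on $\lie f$ and normalizes $\cL$. The Lie algebra of $\cL$ has only finitely many ideals with non-abelian simple quotient. Therefore a subgroup of finite index in $\Aut_0(\Gamma)$ preserves $\ker d\theta'$. Its action on the quotient $\lie{sl}(2,\C)$ is a homomorphism $\phi\mapsto g_\phi\in\PGL(2,\C)$ which satisfies
$$p_i(\phi(\gamma))=g_\phi\,p_i(\gamma)\,g_\phi^{-1}\qquad(\gamma\in\Gamma).$$
The normalizer of $\Lambda_i$ in $\PGL(2,\C)$ preserves the limit circle. It is thus a discrete subgroup of $\PGL(2,\R)$, and contains $\Lambda_i$ with finite index. So $g_\phi\in\Lambda_i$ for all $\phi$ in a subgroup of finite index.
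\end{proof}

\subsection{Lifting automorphisms of a Fuchsian factor}

Fix $i\le s$, and write $\Lambda=\Lambda_i$, $K=K_i$ and $p=p_i$. Let $\omega:\Lambda\to\Out(K)$ be the outer action which belongs to the extension $1\to K\to\Gamma\to\Lambda\to1$.

\begin{lemma}\label{outer}
The homomorphism $\omega$ has finite image.
\end{lemma}

\begin{proof}
Let $S$ be the connected normal subgroup of $G$ which belongs to the ideal defining $\Lambda$, and put $H=\ker p$. Then $H$ centralizes $S$, and $G=SH$. So every element of $\Gamma$ acts on $K$ like an element of the normalizer $H_1$ of $K$ in $H$. Since $p(\Gamma)$ is discrete, LA5 shows that $K$ is a lattice in $H$ and in $H_1$. Thus $H_1/K$ is a compact Lie group, and $H_1^\circ K$ has finite index in $H_1$. As $H_1^\circ$ centralizes the discrete group $K$, the image of $H_1$ in $\Out(K)$ is finite.
\end{proof}

Let $J_i$ be the image in $\Out_0(\Gamma)$ of the group of those $\phi\in\Aut_0(\Gamma)$ which are the identity on $K_i$. It is a normal subgroup of $\Out_0(\Gamma)$.

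\begin{proposition}\label{lift}
For $i\le s$ the following hold:
\begin{itemize}
\item[i)] $\rho_i(J_i)$ has finite index in $\Out(\Lambda_i)$.
\item[ii)] $\rho_j(J_i)=\{1\}$ for $j\ne i$.
\item[iii)] $J_i\cap\ker\rho_i$ is abelian-by-finite.
\end{itemize}
\end{proposition}

\begin{proof}
i) The centre $Z$ of $K$ is an abelian normal subgroup of $\Gamma$. It lies in $N$, so it is finitely generated. Let $\mathcal E$ be the set of equivalence classes of extensions with kernel $K$, quotient $\Lambda$ and outer action $\omega$. By the theorem of Eilenberg and Mac Lane \cite[IV.6]{Brown}, $\mathcal E$ is a principal homogeneous space for $\mathrm H^2(\Lambda,Z)$, compatibly with pull-backs. The group
$$W=\{\psi\in\Aut(\Lambda)\mid\omega\psi=\omega\}$$
has finite index in $\Aut(\Lambda)$ by Lemma \ref{outer}, and it acts on $\mathcal E$ by pull-back. An element $\psi\in W$ fixes the class $[\Gamma]$ if and only if it lifts to an automorphism of $\Gamma$ which is the identity on $K$. Since $\Aut_0(\Gamma)$ has finite index in $\Aut(\Gamma)$, it suffices to show that the orbit of $[\Gamma]$ is finite.

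Choose a torsion-free characteristic subgroup $\Lambda_0\le\ker\omega$ of finite index in $\Lambda$, and let $\mathcal E_0$ be the corresponding set of classes of extensions with quotient $\Lambda_0$. The direct product $K\times\Lambda_0$ is a $W$-fixed base point, so $\mathcal E_0=\mathrm H^2(\Lambda_0,Z)$ as a $W$-set. The group $\Lambda_0$ is free or a closed orientable surface group, and it acts trivially on $Z$. Hence $W$ acts on $\mathrm H^2(\Lambda_0,Z)$ by $\pm1$.

The kernel of the restriction $\mathrm H^2(\Lambda,Z)\to\mathrm H^2(\Lambda_0,Z)$ is finitely generated and is annihilated by $[\Lambda:\Lambda_0]$. So the $W$-equivariant map $\mathcal E\to\mathcal E_0$ has finite fibres, and all orbits in $\mathcal E$ are finite.

ii) The normal subgroup $p_j(K)$ has finite index in $\Lambda_j$ and thus has trivial centralizer. An automorphism of $\Lambda_j$ which is the identity on it is therefore trivial.

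iii) Let $X_1$ be the group of $\phi\in\Aut_0(\Gamma)$ which are the identity on $K$ and inner on $\Lambda$. Its image in $\Out_0(\Gamma)$ is $J_i\cap\ker\rho_i$. The kernel $X_0$ of the natural map $X_1\to\Inn_\Lambda\cong\Lambda$ embeds into $\mathrm Z^1(\Lambda,Z)$, so it is abelian. Let $C$ be the centralizer of $K$ in $\Gamma$. Then $\Inn_C\le X_1$, and $p(C)=\ker\omega$ has finite index in $\Lambda$. Hence $X_0\cdot\Inn_C$ has finite index in $X_1$, which proves iii).
\end{proof}

\subsection{The arithmeticity of $\Out(\Gamma)$}\label{positive}

\begin{proof}[Proof of Theorem \ref{structure} and Theorem \ref{individual} i)]
Put $\rho=(\rho_1,\dots,\rho_s)$. Its image has finite index by Proposition \ref{lift} i) and ii).

Consider the natural homomorphism $\nu:\Out(\Gamma)\to\Out(\Gamma/N)$. If $\phi\in\Aut_0(\Gamma)$ is inner on each of $\Lambda_1,\dots,\Lambda_r$, then it acts on $\pi(\Gamma)$ as conjugation by an element of $\prod\Lambda_i$. Since $\pi(\Gamma)$ has finite index in this product, $\bigcap_{i\le r}\ker\rho_i$ has finite image under $\nu$. By Proposition \ref{rigid}, this intersection has finite index in $\ker\rho$. Hence $\nu(\ker\rho)$ is finite. Moreover $\ker\nu\le\ker\rho$, so $\ker\rho$ is the full preimage of a finite subgroup under $\nu$. It is arithmetic by LA1 and Theorem \ref{relative}.

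If $\Out(\Lambda_i)$ is finite for all $i\le s$, then $\ker\rho$ has finite index in $\Out(\Gamma)$. In this case $\nu$ has finite image, and Theorem \ref{relative} shows that $\Out(\Gamma)$ itself is arithmetic.
\end{proof}

\begin{proof}[Proof that iii) implies i) in Theorem \ref{main}]
The group $\Gamma'$ is finitely generated, so it has a characteristic subgroup of finite index which is isomorphic to a subgroup of finite index in $\Gamma$. The latter is again a lattice without Fuchsian factors. We may therefore assume that $\Gamma$ is characteristic of finite index in $\Gamma'$. Then $N$ is characteristic in $\Gamma'$.

We have just seen that $\Aut(\Gamma)$ has finite image in $\Out(\Gamma/N)$. Since $\Gamma/N$ has trivial centre, an automorphism of $\Gamma'/N$ which is the identity on $\Gamma/N$ is determined by its effect on the finite group $\Gamma'/\Gamma$. It follows that $\Out(\Gamma')$ has finite image in $\Out(\Gamma'/N)$. Now apply Theorem \ref{relative} to $\Gamma'$ and $N$.
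\end{proof}

\begin{proof}[Proof of Corollary \ref{corarith}]
Let $\cH_1$ be the intersection of the kernels of the $\Q$-defined characters of $\cH$. By the theorem of Borel and Harish-Chandra, a subgroup of finite index in $\Gamma$ is a lattice in $\cH_1(\R)^\circ$. Suppose that an ideal $\lie s$ defines a Fuchsian factor of this lattice. It lies in the largest semisimple ideal of $\mathrm{Lie}(\cH_1)$, which is defined over $\Q$ and is normalized by $\cH$. So $\lie s$ is a real simple factor of the Lie algebra of an almost $\Q$-simple normal subgroup of $\cH$. The image of $\Gamma$ in the adjoint group of this subgroup is arithmetic, and hence irreducible modulo the compact factors. Since it acts on $\lie s$ through a discrete group, all other real factors are compact. This contradicts the hypothesis, so the implication just proved applies.
\end{proof}

\section{Lattices with non-arithmetic outer automorphism groups}\label{secnon}

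\subsection{Fuchsian factors which are not small}\label{notsmall}

Suppose that $\Lambda_1$ is a Fuchsian factor of $\Gamma$ and that $\Out(\Gamma)$ has an arithmetic subgroup of finite index. Then $\Out_0(\Gamma)$ has a subgroup of finite index
$$O=R\rtimes(\Delta_1\times\dots\times\Delta_t)$$
as in AR6. Let $q_j:O\to\Delta_j$ be the projections, and put
$$J=O\cap J_1,\qquad Y=J\cap\ker\rho_1 .$$
Both groups are normal in $O$. By Proposition \ref{lift}, $J/Y\cong\rho_1(J)$ has finite index in $\Out(\Lambda_1)$, and $Y$ is abelian-by-finite. By LA2, applied to $\Delta_j$, we obtain
\begin{equation}\label{killed}
q_j(Y)=\{1\}\qquad(1\le j\le t).
\end{equation}

\begin{proof}[Proof of Theorem \ref{individual} ii)]
Assume in the above situation that $\Lambda_1$ is not small. By Lemma \ref{fuchs} ii), $J/Y$ contains the group $P$ of \eqref{path}. We have
$$P=\langle a,b,c\rangle*_{\langle b,c\rangle}\langle b,c,d\rangle ,$$
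and no non-trivial power of $aca^{-1}$ or of $dbd^{-1}$ lies in $\langle b,c\rangle$. By the normal form theorem for amalgams,
$$\Phi=\langle\,aca^{-1},\ dbd^{-1}\,\rangle$$
is free of rank two. By \eqref{killed}, the $q_j$ are defined on $J/Y$. We claim that none of them is injective on $\Phi$.

Suppose first that $\Delta_j$ is a lattice in a group of real rank at least two. By Lemma \ref{fuchs} i), $\Delta'=\Delta_j\cap\ker\rho_1$ has finite index in $\Delta_j$. We have $[J,\Delta']\le Y$, so $q_j(J)$ centralizes $\Delta'$. Hence $q_j(J)=\{1\}$.

Suppose next that the real rank is one. If $q_j(b)=1$ or $q_j(c)=1$, then $q_j$ kills a generator of $\Phi$. Otherwise, $q_j(b)$ and $q_j(c)$ are commuting elements of infinite order in the discrete group $\Delta_j$. They have the same fixed set in the boundary of the symmetric space, and this set consists of one or two points. It is also preserved by $q_j(a)$, which commutes with $q_j(b)$, and by $q_j(d)$, which commutes with $q_j(c)$. So $q_j(P)$ is an elementary discrete group, and hence nilpotent-by-finite. This proves the claim.

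A finite intersection of non-trivial normal subgroups of $\Phi$ is a non-trivial normal subgroup, and so it is not solvable. But the common kernel of the $q_j$ on $J/Y$ is $(J\cap R)/Y$, which is solvable. This is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Clearly i) implies ii), and we proved in Section \ref{positive} that iii) implies i). Suppose that $\Gamma$ has a Fuchsian factor $\Lambda$. Choose a torsion-free subgroup $\Lambda'$ of finite index in $\Lambda$ with Euler characteristic at most $-3$. Its type satisfies $2g-2+n\ge3$, so $3g-3+n\ge2$. The preimage $\Gamma'$ of $\Lambda'$ in $\Gamma$ has $\Lambda'$ as a Fuchsian factor. By Theorem \ref{individual} ii), statement ii) fails for $\Gamma'$.
\end{proof}

\subsection{Examples}\label{examples}

\begin{proof}[Proof of Proposition \ref{sporadic}]
Let the generators $x,y$ of $F_2$ act on the hexagonal lattice $L\subset\R^2$ by two reflections whose mirrors meet at the angle $\pi/3$. The diagonal action on $M=L\oplus L$ is a homomorphism $\omega:F_2\to\mathrm{SO}(4)$ with image of order six. Realize $F_2$ as a lattice in $\PSL(2,\R)$. Then $(m,g)\mapsto((m,\omega(g)),g)$ embeds
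$$\Gamma=M\rtimes F_2$$
as a lattice in $(\R^4\rtimes\mathrm{SO}(4))\times\PSL(2,\R)$. Here $r=s=1$, $\Lambda_1=F_2$ and $K_1=M$. The automorphisms $(m,g)\mapsto(m+c(g),g)$, for cocycles $c$, give a normal subgroup $U=\mathrm H^1(F_2,M)$ of $\Out(\Gamma)$.

Suppose that $\Out(\Gamma)$ has an arithmetic subgroup of finite index. We use the notation of Section \ref{notsmall}, choosing $O$ so small that $\rho_1(O)\le\GL(2,\Z)$ is free. This free group is non-abelian, since it has finite index. Let $C$ be the centralizer of $U\cap O$ in $O$. It is normal in $O$.

Let $u,v$ be a basis of $F_2$, and let $n>0$ be a multiple of six. The automorphism $\psi:u\mapsto u,\ v\mapsto vu^n$ preserves $\omega$, so it extends to $\Gamma$ by the identity on $M$. For sufficiently divisible $n$ the class of this extension lies in $J$. Its inverse acts on $U$ by $c\mapsto c\circ\psi$, where
\begin{equation}\label{twist}
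(c\circ\psi)(u)=c(u),\qquad(c\circ\psi)(v)=c(v)+n\,v\cdot P_u\,c(u).
\end{equation}
Here $P_u$ is the orthogonal projection onto the fixed space of $u$ in $\R^4$.

For $(u,v)=(xy,y)$ we have $P_u=0$. Since $\psi$ has infinite order in $\Out(F_2)$, this shows that $\rho_1(C)\ne\{1\}$.

Next consider the map $c\mapsto(P_xc(x),P_yc(y))$. It vanishes on coboundaries, and it maps $U\otimes\R$ onto the direct sum of the fixed spaces of $x$ and $y$. By \eqref{twist}, the choices $(u,v)=(x,y)$ and $(u,v)=(y,x)$ act on this sum by two copies of the matrices
$$\begin{pmatrix}1&0\\ n/2&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&n/2\\0&1\end{pmatrix},$$
respectively. These matrices generate a free group of rank two. Hence $JC/C$ is not solvable.

Now let $j$ be an index with $q_j(J)\ne\{1\}$. The normal subgroup $J'=J\cap R\Delta_j$ of $O$ contains $[J,\Delta_j]$, so $q_j(J')\ne\{1\}$. By \eqref{killed}, $\rho_1(J')\ne\{1\}$. Thus $\rho_1(C)$ and $\rho_1(J')$ are non-trivial normal subgroups of a non-abelian free group. It follows that $[C,J']\le C\cap R\Delta_j$ is not solvable, and so $q_j(C)\ne\{1\}$.

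The centralizer of $U\cap O$ in the algebraic group $\cO$ is $\Q$-closed and normal. We have just shown that it has non-trivial image in the adjoint group of $\cL_j$. It therefore contains $\cL_j$, and $\Delta_j\le C$. This holds for all $j$ with $q_j(J)\ne\{1\}$, so $J\le RC$. Hence $JC/C$ is solvable, a contradiction.
\end{proof}

We finish with two examples concerning the hypotheses of Theorem \ref{relative}. Let $\Gamma=\Z\times\Phi$ with $\Phi$ a non-abelian free group, and let $N=\Z$ be the centre. Then
$$\Out(\Gamma)=\Hom(\Phi,\Z)\rtimes\big(\{\pm1\}\times\Out(\Phi)\big).$$
If $\Phi$ has infinite rank, the kernel of $\Out(\Gamma)\to\Out(\Phi)$ is uncountable. So finite generation cannot be omitted.

If $\Phi$ has rank four, choose an element of $\Out(\Phi)$ which acts on $\Hom(\Phi,\Z)=\Z^4$ by the matrix
$$T=\begin{pmatrix}1&1\\0&1\end{pmatrix}\oplus\begin{pmatrix}2&1\\1&1\end{pmatrix}.$$
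The preimage of the cyclic group which it generates contains $\Z^4\rtimes\langle T\rangle$ with index two. By \cite[Proposition 12.2]{BG}, such a group can be arithmetic only if $T$ is semisimple or has a unipotent power. Hence this preimage is not arithmetic.

\begin{thebibliography}{99}

\bibitem{BG} O.~Baues, F.~Grunewald, \emph{Automorphism groups of polycyclic-by-finite groups and arithmetic groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006), 213--268. Numbering as in arXiv:math/0511624.

\bibitem{BW} M.~R.~Bridson, R.~D.~Wade, \emph{Actions of higher-rank lattices on free groups}, Compos. Math. 147 (2011), 1573--1580.

\bibitem{Brown} K.~S.~Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem{Deligne} P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A 287 (1978), 203--208.

\bibitem{DP} J.~Der\'e, M.~Pengitore, \emph{Automorphism groups of solvable groups of finite abelian ranks}, arXiv:2506.07991.

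\bibitem{FM} B.~Farb, D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FMasur} B.~Farb, H.~Masur, \emph{Superrigidity and mapping class groups}, Topology 37 (1998), 1169--1176.

\bibitem{GS} T.~Gelander, R.~Slutsky, \emph{On the minimal size of a generating set of lattices in Lie groups}, J. Lie Theory 30 (2020); arXiv:1903.04828.

\bibitem{Geng} A.~Geng, \emph{When are radicals of Lie groups lattice-hereditary?}, New York J. Math. 21 (2015); arXiv:1501.04216.

\bibitem{Gromov} M.~Gromov, \emph{Hyperbolic groups}, in: Essays in group theory, Springer, 1987, 75--263.

\bibitem{GP} F.~Grunewald, V.~Platonov, \emph{Rigidity results for groups with radical, cohomology of finite groups and arithmeticity problems}, Duke Math. J. 100 (1999), 321--358.

\bibitem{Ivanov} N.~V.~Ivanov, \emph{Teichm\"uller modular groups and arithmetic groups}, Zap. Nauchn. Sem. LOMI 167 (1988), 95--110.

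\bibitem{Koberda} T.~Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. 22 (2012), 1541--1590.

\bibitem{MH} C.~Maclachlan, W.~J.~Harvey, \emph{On mapping-class groups and Teichm\"uller spaces}, Proc. London Math. Soc. (3) 30 (1975), 496--512.

\bibitem{Margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{McCool} J.~McCool, \emph{The automorphism groups of finite extensions of free groups}, Bull. London Math. Soc. 20 (1988), 131--135.

\bibitem{Mostow1} G.~D.~Mostow, \emph{Arithmetic subgroups of groups with radical}, Ann. of Math. 93 (1971), 409--438.

\bibitem{Mostow2} G.~D.~Mostow, \emph{Strong rigidity of locally symmetric spaces}, Princeton University Press, 1973.

\bibitem{PR} V.~Platonov, A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

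\bibitem{Prasad} G.~Prasad, \emph{Strong rigidity of $\Q$-rank 1 lattices}, Invent. Math. 21 (1973), 255--286.

\bibitem{Rag} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Segal} D.~Segal, \emph{Polycyclic groups}, Cambridge University Press, 1983.

\bibitem{Studenmund} D.~Studenmund, \emph{Abstract commensurators of lattices in Lie groups}, Comment. Math. Helv. 90 (2015); arXiv:1302.5915.

\bibitem{Wehrfritz} B.~A.~F.~Wehrfritz, \emph{Two remarks on polycyclic groups}, Bull. London Math. Soc. 26 (1994), 543--548.

\end{thebibliography}

\end{document}
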